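\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, times}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\Cu}{\mathcal O}
\newcommand{\U}{\mathcal U}
\newcommand{\Toep}{\mathcal T}
\newcommand{\BB}{\mathbb B}
\newcommand{\KK}{\mathbb K}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fid}{\operatorname{fid}}
\newcommand{\HS}{\operatorname{HS}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}

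\title{Kirchberg's embedding problem fails for algebras with the lifting property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a separable unital \cstar-algebra with the lifting property that has no nonzero $*$-homomorphism into any ultraproduct of exact \cstar-algebras. In particular, it does not embed into an ultrapower of $\Cu_2$. A second example is simple, purely infinite and $\Cu_2$-stable, and has both the local lifting property and the weak expectation property. It follows that $\Cu_2$ is not enforceable even when the players may only use conditions satisfiable in algebras with these two properties. The proof rests on an error correction procedure for tuples of operators that are subject to no relations.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Every separable exact \cstar-algebra embeds into the Cuntz algebra $\Cu_2$ \cite{KP}. The Kirchberg Embedding Problem (KEP) asked whether exactness can be dropped if $\Cu_2$ is replaced by its ultrapower $\Cu_2^\U$; see \cite{GS}. In \cite{G}, Goldbring recast this problem in terms of a game in which two players build a \cstar-algebra out of finite sets of norm inequalities. He showed that KEP has a positive solution precisely when the second player can force the outcome to be $\Cu_2$. He also considered the weaker possibility that the outcome can be forced to have the local lifting property (LLP), in which case it would have both the LLP and the weak expectation property (WEP).

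Several of the embedding problems treated in \cite{G} have since been refuted. The Connes Embedding Problem and the MF problem fell with \cite{MIP}, and Ozawa \cite{Oz} has shown that the hyperfinite II$_1$ factor is not quasidiagonal. KEP itself was refuted by OpenAI \cite{OAI}, with a full group \cstar-algebra that embeds unitally into no ultrapower of a nuclear \cstar-algebra.

One is left to ask how much of nuclearity is needed for an embedding into $\Cu_2^\U$. Kirchberg's work singles out three weakenings of nuclearity: exactness, the WEP and the LLP. Exactness suffices. The WEP does not, by \cite{OAI}, since every separable \cstar-algebra is contained in a separable one with the WEP. For the LLP there were grounds for optimism. The basic example, $C^*(\F_\infty)$, is residually finite-dimensional \cite{Choi} and so embeds into $\Cu_2^\U$. Every algebra with the LLP locally embeds into $C^*(\F_\infty)$ as an operator space \cite{JP}. Moreover, Pisier's non-nuclear algebra with the WEP and the LLP can be taken to be quasidiagonal \cite{Pis}.

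In this paper we show that lifting properties do not suffice either. \emph{There is a finitely generated unital \cstar-algebra with the lifting property that admits no nonzero $*$-homomorphism into any ultraproduct of exact \cstar-algebras} (Theorem \ref{mainLP}). There is also a separable such algebra with a faithful trace (Theorem \ref{maintrace}). Adding the WEP does not help: \emph{there is a separable, unital, simple, purely infinite, $\Cu_2$-stable \cstar-algebra with the WEP and the LLP that embeds into no ultraproduct of exact \cstar-algebras} (Theorem \ref{mainWEP}). We know of no earlier counterexample to KEP with the LLP. Our argument uses none of \cite{MIP,OAI,Oz}.

Here is the idea. It has been known since Wassermann's work \cite{W} that a tuple of unitaries containing infinitely many finite-dimensional irreducible representations of a property (T) group generates a non-exact algebra. We want finitely many relations forcing a tuple $x$ to contain such a family. Imposing the relations of the group would cost us control over lifting, so we leave $x$ free. We ask only that $x$ contain, as a compression, both the trivial representation and $x\otimes\kappa$, where $\kappa$ is a fixed representation. Then $x$ contains every tensor power of $\kappa$.

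This argument does not survive the passage to ultraproducts. There the relation holds only approximately in each coordinate, and the errors grow with the tensor power. We therefore insert a correction step. We construct, by continuous functional calculus, a tuple $z(x)$ of matrices over $C^*(x)$ such that any representation that is roughly contained in $x$ is more accurately contained in $z(x)$. The formula for $z$ does not depend on the representation, and nothing is assumed about the rest of $x$. With $z(x)\otimes \kappa$ in place of $x\otimes\kappa$, the induction runs forever at a fixed level of error. The resulting relation can be solved in a Toeplitz algebra over the full \cstar-algebra of a free group, and this Toeplitz algebra inherits the lifting property.

Several ingredients are borrowed. Detecting non-exactness by tensoring with expanding matrices goes back to \cite{W,JP,PisQE}. The spectral gap comes from the method of Garland and \.Zuk \cite{Gar,Z}, and the use of high-dimensional buildings as two-sided samplers follows Dinur and Kaufman \cite{DK}. Correcting a tuple on a larger Hilbert space is in the spirit of Gowers and Hatami \cite{GH}, and alternating correction with computation is von Neumann's \cite{vN}. The new points are the correction theorem for arbitrary tuples of contractions (Theorem \ref{correction}) and its use in a self-referential relation.

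Section 2 sets up connections on a finite complex and a measure of containment that we call fidelity. Section 3 proves the correction theorem and derives an existential sentence that is bounded away from zero on exact algebras. Section 4 constructs the examples, and Section 5 returns to the game.

\subsection{Background, notation, and conventions}

Unital \cstar-algebras are nonzero, ucp means unital completely positive, and $\otimes$ is the minimal tensor product. Ultraproducts are norm ultraproducts. Our general reference is \cite{BO}.

A unital \cstar-algebra $A$ has the \emph{lifting property} (LP) if every ucp map from $A$ into a quotient $D/J$ of a unital \cstar-algebra has a ucp lift to $D$. It has the LLP if such lifts exist on each finite-dimensional operator subsystem. It has the WEP if, for $A\subseteq\BB(H)$, the inclusion $A\subseteq A^{**}$ extends to a ucp map $\BB(H)\to A^{**}$. We call $(A,D)$ a \emph{nuclear pair} if $A\otimes_{\max}D=A\otimes D$.

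\begin{fact}\label{basic}
\
\begin{enumerate}
\item \textup{(\cite{K93}; \cite[Chapter 13]{BO})} $A$ has the LLP if and only if $(A,\BB(\ell^2))$ is a nuclear pair, and the WEP if and only if $(A,C^*(\F_\infty))$ is a nuclear pair.
\item \textup{(\cite{K94})} $M_d(C^*(\F_r))$ has the LP for all $d$ and $r$.
\item \textup{(\cite{Arv})} For separable $A$, the liftable ucp maps $A\to D/J$ form a point-norm closed set.
\item \textup{(\cite[Theorem 3.9.1]{BO})} If $D\subseteq\BB(H)$ is unital and exact, then the inclusion is a point-norm limit of composites of ucp maps $D\to M_m\to\BB(H)$.
\end{enumerate}
\end{fact}

We write $\HS(K,H)$ for the Hilbert--Schmidt operators from $K$ to $H$. The \emph{unitary dilation} of a contraction $w$ is
$$\begin{pmatrix} w&(1-ww^*)^{1/2}\\ (1-w^*w)^{1/2}&-w^*\end{pmatrix};$$
the dilation of $w^*$ is the adjoint of the dilation of $w$. Two constants are fixed throughout:
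$$\lambda:=10^{-8},\qquad \eta:=1/384.$$

\section{Connections and fidelity}

\subsection{Introducing connections}

A \emph{weighted complex} is a finite connected simplicial complex $Y$, in which every vertex and edge lies in a triangle, together with a probability measure of full support on the ordered triangles $(a,b,c)$ that is invariant under permuting the three entries. We write $V$ for the vertex set, and $\E_a$ and $\E_{a,b}$ for expectation over a random vertex and a random oriented edge, using the marginals of this measure.

For $c\in V$, let $\lk(c)$ be the set of neighbors of $c$ and let $\mu_c$ be the law of $a$ given $c$. Let $L_c(a,b)$ be the probability of $b$ given $c$ and $a$. Then $L_c$ is a self-adjoint Markov operator on $L^2(\lk(c),\mu_c)$, and
\begin{equation}\label{sym}
L_c(a,b)=L_a(c,b).
\end{equation}

\begin{df}
A \emph{connection} on a Hilbert space $H$ is a family $x=(x_{ab})$ of contractions on $H$, indexed by the oriented edges of $Y$, with $x_{ba}=x_{ab}^*$. A \emph{flat connection} is a connection $\rho$ consisting of unitaries on a nonzero \emph{finite-dimensional} space such that $\rho_{ab}\rho_{bc}=\rho_{ac}$ for every triangle.
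\end{df}

An \emph{intertwiner} from a flat connection $\rho$ to a flat connection $\rho'$ is a family $(\xi_a)_{a\in V}$ of linear maps with $\rho'_{ab}\xi_b=\xi_a\rho_{ab}$. Holonomy identifies flat connections and their intertwiners with finite-dimensional unitary representations of $\pi_1(Y)$ and theirs. It respects direct sums, tensor products and complex conjugates, all formed edge by edge. We use the vocabulary of representation theory accordingly.

\subsection{The complex}

\begin{prop}\label{complex}
There is a weighted complex with the following properties.
\begin{enumerate}
\item For every $c$, the operator $L_c$ has norm at most $\lambda$ on functions of mean zero.
\item For every $c$ and every $a\in\lk(c)$, we have $\sum_b\min\big(L_c^2(a,b),\mu_c(b)\big)\geq 1/32$.
\item There is a flat connection $\kappa$ with infinite holonomy group.
\end{enumerate}
\end{prop}

\begin{proof}
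Fix a multiple $n$ of $4$ with $1/(n-2)\leq\lambda$ and a prime $p\equiv1\pmod 4$ with $p^{-1/2}\leq\lambda$. The special unitary group of the standard Hermitian form on $\Q(i)^n$ is compact over $\mathbb R$ and is isomorphic to $\operatorname{SL}_n$ over $\Q_p$. Hence $\Gamma_0:=\operatorname{SU}_n(\Z[i,1/p])$ is a cocompact lattice in $\operatorname{SL}_n(\Q_p)$ \cite[Section 5.4]{PR}. It acts with finite stabilizers and finitely many vertex orbits on the Bruhat--Tits building $X$. This is an infinite, connected, locally finite complex of dimension $n-1$, in which the link of each vertex is the flag complex of proper nonzero subspaces of $(\Z/p)^n$ \cite[Section 6.9]{AB}.

Only finitely many conjugacy classes of $\Gamma_0$ move some vertex a distance at most $2$. As $\Gamma_0$ is residually finite, it has a finite-index normal subgroup $\Gamma$ whose nontrivial elements move every vertex a distance at least $3$. Then $Y:=\Gamma\backslash X$ is a finite simplicial complex with the same vertex links as $X$, and $X\to Y$ is a connected covering with deck group $\Gamma$. The group $\Gamma$ is infinite, so the representation $\pi_1(Y)\to\Gamma\subseteq\operatorname{SU}(n)$ gives (3).

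To weight $Y$, choose a maximal simplex uniformly, and then an ordered triple of distinct vertices in it uniformly. Thus $\mu_c$ picks a dimension uniformly from $\{1,\ldots,n-1\}$ and then a uniform subspace of that dimension. From a subspace $U$, the walk $L_c$ picks one of the other $n-2$ dimensions uniformly and then a uniform subspace of that dimension incident to $U$.

(1) Write $[k]:=(p^k-1)/(p-1)$. Let $R_{ij}$ be the operator that averages a function on $j$-spaces over those incident to a given $i$-space. Then
$$R_{i,i+1}R_{i+1,i}=\frac{A_i+[n-i]}{[i+1][n-i]},$$
where $A_i$ is the adjacency matrix of the Grassmann graph of $i$-spaces. The second largest eigenvalue of $A_i$ is $p^2[i-1][n-i-1]-1$ \cite[Theorem 9.3.3]{BCN}. So on functions of mean zero,
$$\|R_{i+1,i}\|^2=\frac{p\,[i][n-i-1]}{[i+1][n-i]}\leq\frac1p.$$
For $i<j$ we have $R_{ij}=R_{i,i+1}\cdots R_{j-1,j}$ and $R_{ji}=R_{ij}^*$. Hence $L_c=(n-2)^{-1}(R_{ij})_{i\neq j}$ has norm at most $p^{-1/2}$ on functions with mean zero in each dimension. On functions of mean zero that depend only on the dimension, it acts as $-1/(n-2)$.

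(2) Let $U$ be a subspace of dimension $i$. By duality we may assume $i\leq n/2$. Fix $1\leq k\leq n/4$, and let $D_k$ be the set of $k$-spaces that meet $U$ trivially. If $U'\supseteq U$ has dimension $j\geq 3n/4$, then a uniform $k$-subspace of $U'$ contains a line of $U$ with probability at most $[i][k]/[j]\leq 1/(p-1)\leq 1/2$. Taking $U'$ to be the whole space gives $\mu_c(D_k)\geq \frac1{2(n-1)}$. The first step of the walk from $U$ reaches dimension at least $3n/4$ with probability at least $1/4$, so also $L_c^2(U,D_k)\geq\frac1{8(n-1)}$. The stabilizer of $U$ in the general linear group is transitive on $D_k$, so both measures are uniform there. Thus $D_k$ contributes at least $\frac1{8(n-1)}$ to the sum in (2), and there are $n/4$ values of $k$.
\end{proof}

We fix $Y$ and $\kappa$ for the rest of the paper. Property (1) passes to functions $f$ on $\lk(c)$ with values in a Hilbert space: if $\bar f$ denotes the $\mu_c$-mean, then
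\begin{equation}\label{sampler}
\|L_cf-\bar f\|_{L^2(\mu_c)}\leq\lambda\|f-\bar f\|_{L^2(\mu_c)}\leq\lambda\|f\|_{L^2(\mu_c)}.
\end{equation}

\subsection{Fidelity and exactness}

Let $x$ be a connection on $H$ and $\rho$ a flat connection on $K$. Give the space of families $\xi=(\xi_a)_{a\in V}$ in $\HS(K,H)$ the norm $(\E_a\|\xi_a\|^2)^{1/2}$. On it, define a self-adjoint contraction by
$$(T_{x,\rho}\,\xi)_a:=\sum_b\mu_a(b)\,x_{ab}\,\xi_b\,\rho_{ba},\qquad\text{so that}\qquad \langle T_{x,\rho}\,\xi,\xi\rangle=\E_{a,b}\langle x_{ab}\xi_b\rho_{ba},\xi_a\rangle.$$

\begin{df}
The \emph{fidelity} $\Fid(x,\rho)$ is the maximum of the spectrum of $T_{x,\rho}$.
\end{df}

Fidelity depends only on the equivalence class of $\rho$, and it turns direct sums in either variable into maxima.

\begin{lemma}\label{fidprops}
\
\begin{enumerate}
\item $|\Fid(x,\rho)-\Fid(x',\rho)|\leq\max_{a,b}\|x_{ab}-x'_{ab}\|$.
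\item If $\theta$ is a ucp map on $C^*(1,x)$, then $\Fid(\theta(x),\rho)\leq\Fid(x,\rho)$.
\item If $\rho$ is irreducible and $\rho'$ is a summand of $\rho\otimes\kappa$, then $\Fid(x\otimes\kappa,\rho')\geq\Fid(x,\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from the formula for the quadratic form. Under $\HS(K,H)=H\otimes\bar K$, the map $\xi\mapsto x_{ab}\xi\rho_{ba}$ becomes $x_{ab}\otimes\bar\rho_{ab}$. So $T_{x,\rho}$ is a matrix over $C^*(1,x)$ and $T_{\theta(x),\rho}=(\theta\otimes\id)(T_{x,\rho})$, which gives (2). The same description shows that $\Fid(x\otimes\kappa,\rho')=\Fid(x,\bar\kappa\otimes\rho')$. By Frobenius reciprocity $\rho$ is a summand of $\bar\kappa\otimes\rho'$, and (3) follows.
\end{proof}

The next lemma is the usual Garland--\.Zuk computation.

\begin{lemma}\label{gap}
If $\rho$ and $\rho'$ are flat, then $T_{\rho',\rho}$ has no eigenvalue in $(1/2,1)$, and its fixed vectors are the intertwiners from $\rho$ to $\rho'$.
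\end{lemma}

\begin{proof}
Put $\pi:=\rho'\otimes\bar\rho$ and let $\xi$ be a unit eigenvector with eigenvalue $t$. The second claim follows from $\E_{a,b}\|\pi_{ab}\xi_b-\xi_a\|^2=2-2t$. For the first, define $f_c(a):=\pi_{ca}\xi_a$ on $\lk(c)$. Its mean is $t\xi_c$. By flatness and \eqref{sampler},
$$t=\E_c\langle L_cf_c,f_c\rangle\leq t^2+\lambda(1-t^2).$$
If $t<1$, then dividing by $1-t$ gives $t\leq\lambda(1+t)\leq 2\lambda$.
\end{proof}

Let $\mathcal I$ be the set of equivalence classes of irreducible summands of the powers $\kappa^{\otimes k}$, $k\geq0$.

\begin{lemma}\label{unbounded}
The members of $\mathcal I$ have unbounded dimension.
\end{lemma}

\begin{proof}
The matrix coefficients of the members of $\mathcal I$ span an algebra of functions that separates the points of the infinite holonomy group of $\kappa$. Such an algebra is infinite-dimensional, so $\mathcal I$ is infinite. On the other hand, let $\rho$ and $\rho'$ be irreducible flat connections on $\C^d$ with $\max\|\rho_{ab}-\rho'_{ab}\|<1/2$. Then $\Fid(\rho',\rho)>1/2$, so they are equivalent by Lemma \ref{gap}. By compactness, there are only finitely many classes in each dimension.
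\end{proof}

\begin{lemma}\label{small}
If $y$ is a connection on $\C^m$ and $\rho$ is an irreducible flat connection of dimension $d$, then $\Fid(y,\rho)\leq\frac34+\frac m{4d}$.
\end{lemma}

\begin{proof}
Let $\xi$ be a unit eigenvector of $T_{y,\rho}$ for $t:=\Fid(y,\rho)$, and put $h_a:=(\xi_a^*\xi_a)^{1/2}$. Then $\|h\|=1$ and each $h_a$ has rank at most $m$. For an edge $(a,b)$, the operators
$$\begin{pmatrix}y_{ab}\\(1-y_{ab}^*y_{ab})^{1/2}\end{pmatrix}\xi_b\rho_{ba}\qquad\text{and}\qquad\begin{pmatrix}\xi_a\\0\end{pmatrix}$$
have absolute values $\rho_{ab}h_b\rho_{ba}$ and $h_a$. Apply the Araki--Yamagami inequality $\||A|-|B|\|_2^2\leq2\|A-B\|_2^2$ \cite{AY} and average over edges. This gives
$$2-2\langle T_{\rho,\rho}h,h\rangle\leq2(2-2t).$$
By Lemma \ref{gap} and Schur's lemma, the fixed space of $T_{\rho,\rho}$ is spanned by the constant family $d^{-1/2}1$, and the rest of the spectrum is at most $1/2$. Since $\E_a\Tr h_a\leq\sqrt m$, we obtain
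$$2t-1\leq\langle T_{\rho,\rho}h,h\rangle\leq\frac12+\frac m{2d}.\qedhere$$
\end{proof}

\begin{cor}\label{exact}
If the connection $x$ lies in a unital exact \cstar-algebra $D\subseteq\BB(H)$, then $\inf_{\rho\in\mathcal I}\Fid(x,\rho)\leq 3/4$.
\end{cor}

\begin{proof}
Given $\epsilon>0$, Fact \ref{basic}(4) provides ucp maps $\phi:D\to M_m$ and $\psi:M_m\to\BB(H)$ with $\|\psi\phi(x_{ab})-x_{ab}\|\leq\epsilon$ for all edges. By Lemma \ref{fidprops}, $\Fid(x,\rho)\leq\Fid(\phi(x),\rho)+\epsilon$ for every $\rho$. Now use Lemmas \ref{unbounded} and \ref{small}.
\end{proof}

\section{Error correction}

\subsection{The corrected connection}

Let $x$ be any connection on $H$. For $c\in V$, put $H_c:=L^2(\lk(c),\mu_c;H)$ and define a self-adjoint contraction on $H_c$ by
$$(M_cf)(a):=\sum_bL_c(a,b)\,x_{ab}f(b).$$
Let $\chi$ be the function that is $0$ on $[-1,1-3\eta]$, is $1$ on $[1-2\eta,1]$, and is affine in between. It is $\eta^{-1}$-Lipschitz. Put $P_c:=\chi(M_c)$, and for $a\in\lk(c)$ define
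$$e_{c,a}:H_c\to H,\qquad e_{c,a}f:=(P_cf)(a).$$
Because $P_c$ is self-adjoint,
\begin{equation}\label{reproduce}
\sum_a\mu_c(a)\,e_{c,a}^*f(a)=P_cf\qquad(f\in H_c).
\end{equation}

Evaluation at $a$ has norm $\mu_c(a)^{-1/2}$ on $H_c$, which is far larger than $\lambda^{-1}$. It is essential that $P_c$ brings this down to an absolute constant.

\begin{lemma}\label{evaluation}
$\|e_{c,a}\|\leq64$.
\end{lemma}

\begin{proof}
Let $G$ be the spectral subspace of $M_c$ for $[1-3\eta,1]$; it contains the range of the contraction $P_c$. Let $\Lambda<\infty$ be the least constant with $\|f(a)\|\leq\Lambda\|f\|$ for all $f\in G$ and all $a\in\lk(c)$. Each $f\in G$ equals $M_c^2g$ for some $g\in G$ with $\|g\|\leq(1-3\eta)^{-2}\|f\|$. By Proposition \ref{complex}(2), the measure $L_c^2(a,\cdot)$ is the sum of a measure dominated by $\mu_c$ and a measure of mass at most $31/32$. Therefore
$$\|f(a)\|\leq\sum_bL_c^2(a,b)\|g(b)\|\leq\Big(1+\tfrac{31}{32}\Lambda\Big)\|g\|.$$
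It follows that $(1-3\eta)^2\Lambda\leq1+\frac{31}{32}\Lambda$. Since $(1-3\eta)^2\geq1-6\eta=\frac{63}{64}$, we get $\Lambda\leq64$.
\end{proof}

For an oriented edge $(c,d)$, define $y_{cd}:H_d\to H_c$ by
$$y_{cd}:=\sum_aL_c(d,a)\,e_{c,a}^*\,e_{d,a},$$
where $a$ ranges over the vertices that form a triangle with $c$ and $d$. By \eqref{sym}, $y_{dc}=y_{cd}^*$. These operators need not be contractions, so we truncate them. With $g_0(t):=\max(-1,\min(t,1))$, an odd function, define $z_{cd}$ by
\begin{equation}\label{truncate}
\begin{pmatrix}0&z_{cd}\\z_{dc}&0\end{pmatrix}:=g_0\begin{pmatrix}0&y_{cd}\\y_{dc}&0\end{pmatrix}.
\end{equation}
Identify $H_c$ with a subspace of $\C^V\otimes H$ by $f\mapsto(\mu_c(a)^{1/2}f(a))_a$, and extend the $z_{cd}$ by zero.

\begin{df}
The connection $z(x):=(z_{cd})$ on $\C^V\otimes H$ is the \emph{correction} of $x$.
\end{df}

Each $z_{cd}$ is a matrix over $C^*(1,x)$, obtained from $x$ by algebraic operations and continuous functional calculus. In particular, correction commutes with unital $*$-homomorphisms.

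\subsection{The correction theorem}

\begin{thm}\label{correction}
Let $x$ be a connection and $\rho$ a flat connection. If $\Fid(x,\rho)\geq1-2\eta$, then $\Fid(z(x),\rho)\geq1-\eta$.
\end{thm}

\begin{proof}
Let $\rho$ act on $K$. Put $T:=T_{x,\rho}$ and $t:=\Fid(x,\rho)$, and choose a unit vector $\xi$ with $\|T\xi-t\xi\|\leq\lambda$. Define $\Xi_c\in\HS(K,H_c)=L^2(\lk(c),\mu_c;\HS(K,H))$ by
$$\Xi_c(a):=\xi_a\rho_{ac}.$$
Then $\E_c\|\Xi_c\|^2=1$. We show that $\Xi$ witnesses the conclusion. The operators $M_c$, $P_c$ and $e_{c,a}$ act on Hilbert--Schmidt operators by composition on the left.

\smallskip
\noindent\textbf{Step 1: $\Xi_c$ is almost fixed by $P_c$.} For $b\in\lk(a)$, put $f_a(b):=x_{ab}\xi_b\rho_{ba}$. The mean of $f_a$ is $(T\xi)_a$, and $\E_a\|f_a\|^2\leq1$. On a triangle we have $\rho_{bc}=\rho_{ba}\rho_{ac}$, so \eqref{sym} gives
$$(M_c\Xi_c)(a)=\sum_bL_a(c,b)\,x_{ab}\xi_b\rho_{ba}\rho_{ac}=(L_af_a)(c)\,\rho_{ac}.$$
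By \eqref{sampler}, applied in the link of $a$, we have $\E_{a,c}\|(L_af_a)(c)-(T\xi)_a\|^2\leq\lambda^2$. Hence $\E_c\|M_c\Xi_c-t\Xi_c\|^2\leq(2\lambda)^2$. Since $\chi(t)=1$, we have $|\chi(s)-1|\leq|s-t|/\eta$ for all $s\in[-1,1]$. The spectral theorem now yields
\begin{equation}\label{step1}
\big(\E_c\|P_c\Xi_c-\Xi_c\|^2\big)^{1/2}\leq2\lambda/\eta=768\lambda.
\end{equation}

\smallskip
\noindent\textbf{Step 2: $\Xi$ almost intertwines $\rho$ with $y$.} For $a\in\lk(c)$, put $h_c(a):=e_{c,a}^*\Xi_c(a)$. By \eqref{reproduce}, the mean of $h_c$ is $P_c\Xi_c$. By Lemma \ref{evaluation}, $\E_c\|h_c\|^2\leq64^2$. For every triangle $(a,c,d)$, flatness gives $\Xi_d(a)\rho_{dc}=\Xi_c(a)$. Consequently
\begin{align*}
y_{cd}\Xi_d\rho_{dc}-\Xi_c={}&\sum_aL_c(d,a)\,e_{c,a}^*\big[(P_d\Xi_d-\Xi_d)(a)\big]\rho_{dc}\\
&+\big[(L_ch_c)(d)-P_c\Xi_c\big]+\big[P_c\Xi_c-\Xi_c\big].
\end{align*}
We bound the root mean square of each term over a random edge $(c,d)$. If $a$ is drawn from $L_c(d,\cdot)$, then $(d,a)$ is again a random edge. So the first term contributes at most $64\cdot768\lambda$, by Jensen's inequality, Lemma \ref{evaluation} and \eqref{step1}. The second contributes at most $64\lambda$, by \eqref{sampler} in the link of $c$. The third contributes at most $768\lambda$. Altogether,
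\begin{equation}\label{step2}
\big(\E_{c,d}\|y_{cd}\Xi_d\rho_{dc}-\Xi_c\|^2\big)^{1/2}\leq 5\cdot10^4\lambda<\eta.
\end{equation}

\smallskip
\noindent\textbf{Step 3: truncation does no harm.} We have $|g_0(s)-1|\leq|s-1|$ for all real $s$. Apply this to the self-adjoint matrix in \eqref{truncate} and the vector $(\Xi_c,\Xi_d\rho_{dc})$. It shows that
$$\|z_{cd}\Xi_d\rho_{dc}-\Xi_c\|^2+\|z_{dc}\Xi_c\rho_{cd}-\Xi_d\|^2$$
is at most the same expression with $y$ in place of $z$. Averaging over edges, we see that \eqref{step2} also holds for $z$. By the Cauchy--Schwarz inequality,
$$\Fid(z(x),\rho)\geq\E_{c,d}\langle z_{cd}\Xi_d\rho_{dc},\Xi_c\rangle\geq1-\eta.\qedhere$$
\end{proof}

\subsection{A sentence that detects non-exactness}

Let $r$ be the number of edges of $Y$, and fix an orientation of each. We identify an $r$-tuple $x=(x_1,\ldots,x_r)$ of unitaries in a unital \cstar-algebra $D$ with the connection it defines. Let $\mathbf 1$ be the connection all of whose entries are $1_D$. Define $\beta(x)$ to be the edge by edge unitary dilation of
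$$(z(x)\otimes\kappa)\oplus\mathbf 1.$$
This is an $r$-tuple of unitaries in $M_N(D)$, where $N:=2(|V|\dim\kappa+1)$. The operation $x\mapsto\beta(x)$ commutes with unital $*$-homomorphisms.

\begin{thm}\label{obstruction}
Let $x$ be an $r$-tuple of unitaries in a unital \cstar-algebra $D$. Suppose that some ucp map $\theta:D\to M_N(D)$ satisfies $\|\theta(x_i)-\beta(x)_i\|\leq\eta$ for all $i$. Then $D$ is not exact.
\end{thm}

\begin{proof}
Since $\theta$ preserves adjoints, the assumed inequality holds for both orientations of each edge. By Lemma \ref{fidprops}(1) and (2), every flat $\rho'$ satisfies
\begin{equation}\label{recursion}
\Fid(x,\rho')\geq\Fid(\beta(x),\rho')-\eta\geq\max\big(\Fid(z(x)\otimes\kappa,\rho'),\ \Fid(\mathbf 1,\rho')\big)-\eta.
\end{equation}
We claim that $\Fid(x,\rho')\geq1-2\eta$ for every irreducible summand $\rho'$ of $\kappa^{\otimes k}$. For $k=0$, the connection $\rho'$ is trivial and $\Fid(\mathbf 1,\rho')=1$. For $k>0$, it is a summand of $\rho\otimes\kappa$ for some irreducible summand $\rho$ of $\kappa^{\otimes(k-1)}$. Lemma \ref{fidprops}(3), the induction hypothesis and Theorem \ref{correction} give
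$$\Fid(z(x)\otimes\kappa,\rho')\geq\Fid(z(x),\rho)\geq1-\eta.$$
In both cases the claim follows from \eqref{recursion}. As $1-2\eta>3/4$, Corollary \ref{exact} shows that $D$ is not exact.
\end{proof}

\begin{df}
For a unital \cstar-algebra $D$, set
$$\sigma^D:=\inf_{x,W}\ \max_{1\leq i\leq r}\big\|W^*(1_{N+1}\otimes x_i)W-\beta(x)_i\big\|,$$
where $x$ ranges over $r$-tuples of unitaries in $D$ and $W$ over $(N+1)\times N$ matrices over $D$ with $W^*W=1$.
\end{df}

\begin{cor}\label{criterion}
If $\sigma^A<\eta$, then every $*$-homomorphism from $A$ into an ultraproduct of exact \cstar-algebras is zero.
\end{cor}

\begin{proof}
Suppose that $\pi:A\to\prod_\U D_j$ is nonzero, with each $D_j$ exact. Lift $\pi(1)$ to a family of projections and pass to the corners, which are exact. We may thus assume that the $D_j$ and $\pi$ are unital. Let $(x,W)$ witness $\sigma^A<\eta$. By polar decomposition, its image lifts to unitary tuples $x^{(j)}$ and isometries $W^{(j)}$ over $D_j$. Since $\beta$ commutes with the quotient map and with the coordinate maps of $\prod_jD_j$, these witness $\sigma^{D_j}<\eta$ for $\U$-almost all $j$. This contradicts Theorem \ref{obstruction}.
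\end{proof}

\section{Lifting properties and embedding problems}

It remains to find algebras with good lifting properties in which $\sigma$ is small.

\subsection{The lifting property}

Let $B:=C^*(\F_r)$, with canonical generators $u=(u_1,\ldots,u_r)$. The assignment $u_i\mapsto\beta(u)_i$ defines a unital $*$-homomorphism $\alpha:B\to M_N(B)$. Define its iterates $\alpha_j:B\to M_N^{\otimes j}\otimes B$ by $\alpha_0:=\id$ and $\alpha_{j+1}:=(\id_{M_N}\otimes\alpha_j)\circ\alpha$.

Represent $B$ faithfully and unitally on a Hilbert space $H$. On $\bigoplus_{j\geq0}(\C^N)^{\otimes j}\otimes H$, whose $j$th summand we call \emph{level $j$}, consider
$$\pi(b):=\bigoplus_j\alpha_j(b)\quad(b\in B),\qquad S_k\zeta:=\delta_k\otimes\zeta\quad(1\leq k\leq N).$$
Let $\Toep$ be the \cstar-algebra generated by $\pi(B)$ and $S_1,\ldots,S_N$. The $S_k$ are isometries with orthogonal ranges, and
\begin{equation}\label{covariance}
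\pi(b)S_l=\sum_kS_k\,\pi(\alpha(b)_{kl}).
\end{equation}
So the elements $S_v\pi(b)S_w^*$, with $v$ and $w$ words in $\{1,\ldots,N\}$, span a dense subspace of $\Toep$. The following argument is of a kind familiar for Pimsner algebras; compare \cite{SZ}.

\begin{lemma}\label{factor}
The identity map of $\Toep$ is a point-norm limit of composites of ucp maps $\Toep\to M_d(B)\to\Toep$.
\end{lemma}

\begin{proof}
Let $Q_j:=\sum_{|v|=j}S_vS_v^*$, the projection onto the levels $\geq j$. Fix $L\geq1$ and let $d$ be the number of words of length less than $L$. Compression to the levels below $L$ is a ucp map $\phi_L:\Toep\to M_d(B)$. Define completely positive maps $M_d(B)\to\Toep$ by
$$\psi_L((b_{vw})):=\sum_{v,w}S_v\pi(b_{vw})S_w^*,\qquad \iota_L((b_{vw})):=\sum_{v,w}S_v\pi(b_{vw})(1-Q_1)S_w^*.$$
Note that $\iota_L\phi_L(y)=(1-Q_L)y(1-Q_L)$. Put
$$g_L:=L^{-1}\psi_L(1)=L^{-1}\sum_{j<L}Q_j,\qquad h_L:=(1-g_L)^{1/2}.$$
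Then $\Psi_L:=L^{-1}\psi_L+h_L\,\iota_L(\cdot)\,h_L$ is ucp.

Let $y=S_v\pi(b)S_w^*$ and $\ell:=\max(|v|,|w|)$. Iterating \eqref{covariance} gives
$$\sum_{|s|=|s'|=j}S_s\,\pi(\alpha_j(b)_{ss'})\,S_{s'}^*=\pi(b)Q_j,$$
and hence $\psi_L\phi_L(y)=\sum_{j<L-\ell}S_v\pi(b)Q_jS_w^*$. So $L^{-1}\psi_L\phi_L(y)$ is within $\ell\|b\|/L$ of $S_v\pi(b)g_LS_w^*$.

The operator $g_L$ acts on level $j$ as the scalar $\min(1,(j+1)/L)$. Thus $h_L$ is supported on the levels below $L$, commutes with $\pi(B)$, and satisfies $\|[h_L,S_k]\|\leq L^{-1/2}$. Therefore $h_L\iota_L\phi_L(y)h_L=h_Lyh_L$, and this differs from $S_v\pi(b)(1-g_L)S_w^*$ by a term tending to zero with $1/L$. Adding the two estimates shows that $\Psi_L\phi_L(y)\to y$.
\end{proof}

\begin{thm}\label{mainLP}
The finitely generated unital \cstar-algebra $\Toep$ has the LP and admits no nonzero $*$-homomorphism into any ultraproduct of exact \cstar-algebras. In particular, it does not embed into $\Cu_2^\U$.
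\end{thm}

\begin{proof}
Let $\theta:\Toep\to D/J$ be ucp. Each $\theta\Psi_L$ lifts by Fact \ref{basic}(2), so each $\theta\Psi_L\phi_L$ lifts, and then $\theta$ lifts by Fact \ref{basic}(3). For the second claim, put $x_i:=\pi(u_i)$, and let $W$ have first row $(S_1,\ldots,S_N)$ and all other rows zero. By \eqref{covariance}, this pair witnesses $\sigma^\Toep=0$, so Corollary \ref{criterion} applies.
\end{proof}

\begin{rmk}
By the LP, a surjection $C^*(\F_\infty)\to\Toep$ has a ucp section. So $\Cu_2^\U$-embeddability does not pass to semisplit quotients, even of residually finite-dimensional algebras.
\end{rmk}

\subsection{Algebras with a faithful trace}

The proper isometries in $\Toep$ are not the source of the obstruction.

\begin{thm}\label{maintrace}
There is a separable unital \cstar-algebra with the LP and a faithful tracial state that admits no nonzero $*$-homomorphism into any ultraproduct of exact \cstar-algebras.
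\end{thm}

\begin{proof}
Put $m:=N+1$ and let $t_1,\ldots,t_m$ be the canonical generators of $\Cu_m$. The circle acts on $\Toep$ and on $\Cu_m$, with $\pi(B)$ in degree $0$ and the $S_k$ and $t_j$ in degree $1$. Let $A$ be the fixed point algebra of the diagonal action on $\Toep\otimes\Cu_m$. It is the range of a conditional expectation, and $\Cu_m$ is nuclear. So the conclusion of Lemma \ref{factor} holds for $A$, and $A$ has the LP as before.

The elements $x_i:=\pi(u_i)\otimes1$ and $W_{jk}:=S_k\otimes t_j^*$ lie in $A$. For $b\in B$,
$$\sum_jW_{jk}^*(\pi(b)\otimes1)W_{jl}=S_k^*\pi(b)S_l\otimes\sum_jt_jt_j^*=\pi(\alpha(b)_{kl})\otimes1.$$
Hence $W^*W=1$ and $\sigma^A=0$, and Corollary \ref{criterion} applies.

Finally, let $\tau$ be a faithful tracial state on $B$ \cite{Choi}. For $y\in\Toep$, let $y_j\in M_{N^j}(B)$ be its compression to level $j$. Then
$$\varphi(y):=(1-N/m)\sum_{j\geq0}m^{-j}(\Tr\otimes\tau)(y_j)$$
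is a faithful circle-invariant state on $\Toep$. If $y$ has degree $k$ and $y'$ has degree $-k$, then $\varphi(yy')=m^{-k}\varphi(y'y)$. The canonical circle-invariant state $\varphi'$ on $\Cu_m$ is faithful and satisfies the same identity. The algebra $A$ is the closed span of elementary tensors of total degree $0$, and on these the two factors $m^{\pm k}$ cancel. So the faithful state $\varphi\otimes\varphi'$ is tracial on $A$.
\end{proof}

\subsection{The weak expectation property}

We now run a similar construction over a different coefficient algebra. For a \cstar-correspondence $X$ over a unital \cstar-algebra $B$, with unital left action, let $\Toep_X$ be its Toeplitz--Pimsner algebra \cite{Pim}. It contains $B$ unitally and is generated by $B$ and the creation operators $S_\xi$ on $\bigoplus_jX^{\otimes j}$, which satisfy $S_\xi^*bS_\zeta=\langle\xi,b\zeta\rangle$.

\begin{fact}\label{twofacts}
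\
\begin{enumerate}
\item \textup{(Pisier \cite{Pis})} There is a separable \cstar-algebra $P$ with the WEP and the LLP such that every finite-dimensional subspace of $C^*(\F_\infty)$ is, for every $\epsilon>0$, completely $(1+\epsilon)$-isomorphic to a subspace of $P$.
\item \textup{(Kumjian \cite{Kum})} Let $B\subseteq\BB(\ell^2)$ be a separable unital \cstar-subalgebra containing no nonzero compact operator. Let $X$ be the Hilbert $B$-module $\ell^2\otimes B$, with $B$ acting on the left through $\ell^2$. Then $\Toep_X$ is simple and purely infinite.
\end{enumerate}
\end{fact}

Adjoining a unit preserves the WEP and the LLP, so we take $P$ to be unital. The next lemma is proved in the same way as the corresponding statement for nuclearity in \cite{Kat}.

\begin{lemma}\label{pairs}
Let $B$ be separable and unital, and let $X$ be countably generated. If $(B,D)$ is a nuclear pair, then so is $(\Toep_X,D)$. In particular, $\Toep_X$ inherits each of the WEP and the LLP from $B$.
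\end{lemma}

\begin{proof}
Let $I_0:=B$, and for $j\geq1$ let $I_j$ be the closed span of the $S_\xi S_\zeta^*$ with $\xi,\zeta\in X^{\otimes j}$. Then $I_j\cong\KK(X^{\otimes j})$, which is a corner of $B\otimes\KK$ by Kasparov's stabilization theorem. So $(I_j,D)$ is a nuclear pair. The \cstar-algebra $C_k:=I_0+\cdots+I_k$ has $I_k$ as an ideal. Inspecting the summands $X^{\otimes0},\ldots,X^{\otimes(k-1)}$ in turn shows that $C_{k-1}\cap I_k=0$, so $C_k$ is a split extension of $C_{k-1}$ by $I_k$. Both tensor products preserve split exact sequences, so each $(C_k,D)$ is a nuclear pair. The same then holds for $C:=\overline{\bigcup_kC_k}$, the fixed point algebra of the gauge action.

The quotient map $\Toep_X\otimes_{\max}D\to\Toep_X\otimes D$ is equivariant for the gauge action. The fixed point algebra of its domain is a \cstar-completion of the algebraic tensor product of $C$ and $D$, so the map is injective there. Averaging over the circle is faithful, so the map is injective.
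\end{proof}

\begin{cor}\label{simple}
Every separable unital \cstar-algebra $B$ embeds unitally into a separable, simple, purely infinite, $\Cu_2$-stable \cstar-algebra that has the WEP if $B$ does and has the LLP if $B$ does.
\end{cor}

\begin{proof}
Take $\Toep_X\otimes\Cu_2$, with $X$ as in Fact \ref{twofacts}(2).
\end{proof}

We also need a completely positive form of an extension property that goes back to Kirchberg \cite{K93}.

\begin{lemma}\label{extend}
Let $B$ be separable and unital with the LLP, and let $D\subseteq\BB(H)$ be unital with the WEP. Let $b_1,\ldots,b_k\in B$ and $d_1,\ldots,d_k\in D$. If some ucp map $\theta:B\to\BB(H)$ satisfies $\|\theta(b_i)-d_i\|<\epsilon$ for all $i$, then so does some ucp map $B\to D$.
\end{lemma}

\begin{proof}
Let $E\subseteq B$ be a finite-dimensional operator system containing the $b_i$. We first find such a map on $E$. By the WEP, we may replace $\theta$ by a ucp map into $D^{**}$ satisfying the same inequalities. By Kaplansky's density theorem, $D^{**}$ is a quotient of the \cstar-algebra of bounded $*$-strongly convergent nets in $D$, indexed by a suitable directed set. The LLP therefore exhibits $\theta|_E$ as a point-weak$^*$ limit of ucp maps $E\to D$. These maps form a convex set, so by the Hahn--Banach theorem one of them, say $\theta_1$, satisfies $\|\theta_1(b_i)-d_i\|<\epsilon$ for all $i$.

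Choose finite-dimensional operator systems $E=E_1\subseteq E_2\subseteq\cdots$ with dense union. Given a ucp map $\theta_j:E_j\to D$, extend it to a ucp map $B\to\BB(H)$ by Arveson's theorem. Applying the first paragraph to a basis of $E_j$ gives a ucp map $\theta_{j+1}:E_{j+1}\to D$ with $\|\theta_{j+1}|_{E_j}-\theta_j\|$ as small as we please. If these errors have a small enough sum, then the $\theta_j$ converge to the required map.
\end{proof}

\begin{thm}\label{mainWEP}
There is a separable, unital, simple, purely infinite, $\Cu_2$-stable \cstar-algebra $A$ with the WEP and the LLP such that $\sigma^A<\eta$. In particular, $A$ embeds into no ultraproduct of exact \cstar-algebras.
\end{thm}

\begin{proof}
Choose $\epsilon>0$ with $\epsilon+\sqrt{2\epsilon}<\eta$, and let $u_0,u_1,\ldots$ be the generators of $C^*(\F_\infty)$. By Fact \ref{twofacts}(1), there are contractions $w_0,\ldots,w_r\in P$ such that the linear map $w_i\mapsto u_i$ has cb-norm at most $1+\epsilon$. Let $v_i\in B:=M_2(P)$ be the unitary dilation of $w_i$, and put $x_i:=v_0^*v_i$ for $1\leq i\leq r$.

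Multiply on the left by $v_0$, take the upper left corner, apply $w_i\mapsto u_i$, and multiply on the left by $u_0^*$. This gives a unital map on $\operatorname{span}\{1,x_1,\ldots,x_r\}$ of cb-norm at most $1+\epsilon$ that sends $x_i$ to $u_0^*u_i$. The $u_0^*u_i$ are part of a free basis, so we may compose with a unital $*$-homomorphism sending them to the $\beta(x)_i$. We obtain a unital map $x_i\mapsto\beta(x)_i$ into $M_N(B)\subseteq\BB(H)$, of cb-norm $c\in[1,1+\epsilon]$.

By the extension and factorization theorems for completely bounded maps \cite[Chapter 8]{Pau}, this map is the restriction of $cV_1^*\pi(\cdot)V_2$, where $\pi$ is a unital representation of $B$ and $V_1,V_2$ are isometries. Unitality gives $V_1^*V_2=c^{-1}$, so $\|V_1-V_2\|^2=2-2/c\leq2\epsilon$. Hence the ucp map $V_1^*\pi(\cdot)V_1$ sends $x_i$ to within $\epsilon+\sqrt{2\epsilon}$ of $\beta(x)_i$. By Lemma \ref{extend}, there is a ucp map $\Phi:B\to M_N(B)$ with $\|\Phi(x_i)-\beta(x)_i\|<\eta$ for all $i$.

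Let $X:=B\otimes_\Phi B^N$ be the Stinespring correspondence of $\Phi$. The creation operators $S_k$ of the vectors $1\otimes\delta_k$ satisfy $S_k^*bS_l=\Phi(b)_{kl}$ for $b\in B$. As in the proof of Theorem \ref{mainLP}, they witness $\sigma^{\Toep_X}<\eta$. By Lemma \ref{pairs}, $\Toep_X$ has the WEP and the LLP. Take $A\supseteq\Toep_X$ as in Corollary \ref{simple}. Then $\sigma^A\leq\sigma^{\Toep_X}<\eta$, and Corollary \ref{criterion} applies.
\end{proof}

\section{The game revisited}

In the game of \cite{G}, players $\forall$ and $\exists$ alternately enlarge a \emph{condition}, that is, a finite satisfiable set of strict inequalities on the norms of $*$-polynomials in countably many constants. After $\omega$ moves they have described a unital \cstar-algebra, the \emph{compiled algebra}. A property is \emph{enforceable} if $\exists$ can guarantee that the compiled algebra has it.

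For a class $\mathcal K$ of separable unital \cstar-algebras, let the \emph{$\mathcal K$-game} be the version in which every condition must be satisfiable in a member of $\mathcal K$. This is the game of \cite{G} for the universal theory of $\mathcal K$. If $\mathcal K$ is the class of nuclear algebras, or of exact algebras, then this is the universal theory of $\Cu_2$, and $\Cu_2$ is enforceable by \cite[Section 5.2]{G}. For the classes studied here the outcome is different.

\begin{cor}\label{game}
Let $\mathcal K$ be the class of separable unital \cstar-algebras with the LLP, or the class of those with both the WEP and the LLP. In the $\mathcal K$-game, it is enforceable that the compiled algebra has no nonzero $*$-homomorphism into any ultraproduct of exact \cstar-algebras. In particular, $\Cu_2$ is not enforceable.
\end{cor}

\begin{proof}
Suppose that $\forall$ opens with a condition $p$ satisfiable in $B\in\mathcal K$. Let $A$ be as in Theorem \ref{mainWEP}, and apply Corollary \ref{simple} to $A\oplus B$ to obtain $C\in\mathcal K$. Since $C$ is $\Cu_2$-stable, $K_0(C)=0$. Since it is also simple and purely infinite, all of its nonzero projections are equivalent \cite{Cun}. So each nonzero corner of $C$ is isomorphic to $C$, and both $A$ and $B$ embed unitally into $C$. Thus $p$ is satisfiable in $C$, and $\sigma^C<\eta$.

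Name a witness $(x,W)$ to the last inequality by constants not occurring in $p$. On unitary tuples, the entries of $\beta(x)$ are uniform limits of $*$-polynomials in $x$. Moreover, approximate unitaries and approximate isometries are close to exact ones. Hence there is a finite set $q$ of strict inequalities, true of $(x,W)$, such that $\sigma^D<\eta$ whenever $q$ is satisfiable in $D$. Player $\exists$ plays $p\cup q$, and Corollary \ref{criterion} then applies to the compiled algebra.
\end{proof}

Corollary \ref{game} rules out $\Cu_2$, but it does not decide whether some other algebra takes its place. We leave this open.

\begin{question}
Is there an enforceable algebra for the $\mathcal K$-game when $\mathcal K$ is the class of separable unital \cstar-algebras with the LLP?
\end{question}

\begin{thebibliography}{99}

\bibitem{AB} P. Abramenko and K. S. Brown, \emph{Buildings: theory and applications}, Graduate Texts in Mathematics 248, Springer, 2008.

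\bibitem{AY} H. Araki and S. Yamagami, \emph{An inequality for Hilbert--Schmidt norm}, Comm. Math. Phys. \textbf{81} (1981), 89--96.

\bibitem{Arv} W. Arveson, \emph{Notes on extensions of \cstar-algebras}, Duke Math. J. \textbf{44} (1977), 329--355.

\bibitem{BCN} A. E. Brouwer, A. M. Cohen and A. Neumaier, \emph{Distance-regular graphs}, Springer, 1989.

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{\cstar-algebras and finite-dimensional approximations}, Graduate Studies in Mathematics 88, Amer. Math. Soc., 2008.

\bibitem{Choi} M.-D. Choi, \emph{The full \cstar-algebra of the free group on two generators}, Pacific J. Math. \textbf{87} (1980), 41--48.

\bibitem{Cun} J. Cuntz, \emph{K-theory for certain \cstar-algebras}, Ann. of Math. \textbf{113} (1981), 181--197.

\bibitem{DK} I. Dinur and T. Kaufman, \emph{High dimensional expanders imply agreement expanders}, Proceedings of FOCS 2017, 974--985.

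\bibitem{Gar} H. Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. \textbf{97} (1973), 375--423.

\bibitem{G} I. Goldbring, \emph{Enforceable operator algebras}, arXiv:1706.09048.

\bibitem{GS} I. Goldbring and T. Sinclair, \emph{On Kirchberg's embedding problem}, J. Funct. Anal. \textbf{269} (2015), 155--198.

\bibitem{GH} W. T. Gowers and O. Hatami, \emph{Inverse and stability theorems for approximate representations of finite groups}, Sb. Math. \textbf{208} (2017), 1784--1817.

\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, \emph{$\mathrm{MIP}^*=\mathrm{RE}$}, arXiv:2001.04383.

\bibitem{JP} M. Junge and G. Pisier, \emph{Bilinear forms on exact operator spaces and $B(H)\otimes B(H)$}, Geom. Funct. Anal. \textbf{5} (1995), 329--363.

\bibitem{Kat} T. Katsura, \emph{On \cstar-algebras associated with \cstar-correspondences}, J. Funct. Anal. \textbf{217} (2004), 366--401.

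\bibitem{K93} E. Kirchberg, \emph{On non-semisplit extensions, tensor products and exactness of group \cstar-algebras}, Invent. Math. \textbf{112} (1993), 449--489.

\bibitem{K94} E. Kirchberg, \emph{Commutants of unitaries in UHF algebras and functorial properties of exactness}, J. Reine Angew. Math. \textbf{452} (1994), 39--77.

\bibitem{KP} E. Kirchberg and N. C. Phillips, \emph{Embedding of exact \cstar-algebras in the Cuntz algebra $\Cu_2$}, J. Reine Angew. Math. \textbf{525} (2000), 17--53.

\bibitem{Kum} A. Kumjian, \emph{On certain Cuntz--Pimsner algebras}, Pacific J. Math. \textbf{217} (2004), 275--289.

\bibitem{vN} J. von Neumann, \emph{Probabilistic logics and the synthesis of reliable organisms from unreliable components}, in Automata Studies, Princeton Univ. Press, 1956, 43--98.

\bibitem{OAI} OpenAI, \emph{An explicit obstruction to nuclear norm-ultrapower embeddings}, preprint, September 2026, \texttt{github.com/openai/math}.

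\bibitem{Oz} N. Ozawa, \emph{The hyperfinite II$_1$ factor is not quasidiagonal}, arXiv:2609.08892.

\bibitem{Pau} V. Paulsen, \emph{Completely bounded maps and operator algebras}, Cambridge Univ. Press, 2002.

\bibitem{Pim} M. V. Pimsner, \emph{A class of \cstar-algebras generalizing both Cuntz--Krieger algebras and crossed products by $\Z$}, in Free probability theory, Fields Inst. Commun. 12, 1997, 189--212.

\bibitem{PisQE} G. Pisier, \emph{Quantum expanders and geometry of operator spaces}, J. Eur. Math. Soc. \textbf{16} (2014), 1183--1219.

\bibitem{Pis} G. Pisier, \emph{A non-nuclear \cstar-algebra with the weak expectation property and the local lifting property}, Invent. Math. \textbf{222} (2020), 513--544.

\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{SZ} A. Skalski and J. Zacharias, \emph{On approximation properties of Pimsner algebras and crossed products by Hilbert bimodules}, Rocky Mountain J. Math. \textbf{40} (2010), 609--625.

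\bibitem{W} S. Wassermann, \emph{\cstar-algebras associated with groups with Kazhdan's property T}, Ann. of Math. \textbf{134} (1991), 423--431.

\bibitem{Z} A. \.Zuk, \emph{Property (T) and Kazhdan constants for discrete groups}, Geom. Funct. Anal. \textbf{13} (2003), 643--670.

\end{thebibliography}

\end{document}
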